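\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\title{On distortion in homeomorphism groups of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{thm}{section}

\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\begin{abstract}
We determine the distortion elements in the identity component of the homeomorphism group of a closed smooth manifold of dimension at least five. On tori, and more generally on non-positively curved manifolds, they are exactly the non-spreading homeomorphisms. In contrast, every closed $3$-manifold with infinite fundamental group carries a non-spreading homeomorphism which is undistorted. We also show that, in dimension at least five, the fragmentation metric is quasi-isometric to a homotopy-theoretic width of isotopies.
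\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the large scale geometry of homeomorphism groups and its relation to dynamics. Distortion elements became a standard tool in the study of group actions through the work of Polterovich \cite{Pol02} and of Franks and Handel \cite{FH06}. In the $C^0$-setting, Calegari and Freedman proved that every homeomorphism of a sphere is distorted \cite{CF06}, and Militon came within a logarithmic factor of a dynamical characterization of distorted homeomorphisms of surfaces \cite{Mil14}. Mann and Rosendal then showed that the identity component of the homeomorphism group of any closed manifold has a well-defined quasi-isometry type \cite{MR18}, see also \cite{LRM18} and the recent survey \cite[Section 8]{Ros26}. In dimension at least three, these works give lower bounds for the resulting metric. To our knowledge, no matching upper bound and no description of the distortion elements has been available for any such manifold with infinite fundamental group, tori included. We provide both in dimension at least five, by a squeezing argument resembling one which Serraille and Stojisavljevi\'c used for contact homeomorphisms \cite{SS24}.

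\subsection{Distortion and spreading}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n$, and $\widetilde M$ is its universal cover. The distance on both is denoted by $d$. We write $G=\Homeo_0(M)$ for the group of homeomorphisms isotopic to the identity. All isotopies start at the identity.

\begin{dfn}
An element $f\in G$ is \emph{distorted} if it lies in the subgroup generated by a finite set $S\subset G$ whose word length satisfies $|f^k|_S=o(k)$. It is \emph{non-spreading} if $\diam \tilde f^k(\mathcal D)=o(k)$ for every compact $\mathcal D\subset \widetilde M$, where $\tilde f$ is any lift of $f$.
\end{dfn}

Militon observed that, in every dimension, distorted homeomorphisms are non-spreading. For closed orientable surfaces he proved a partial converse: $f$ is distorted provided that the diameters $d_k$ of the images of a fundamental domain satisfy $d_k\log d_k=o(k)$, see \cite{Mil14}. His argument manipulates curves and is specific to surfaces. Our first two results show what becomes of the converse in higher dimensions.

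\begin{thm}\label{Thm:NPC}
Assume that $n\geq 5$ and that $M$ has non-positive sectional curvature. Then $f\in G$ is distorted if and only if it is non-spreading.
\end{thm}

For example, $f\in \Homeo_0(T^n)$, $n\geq 5$, is distorted if and only if it is a pseudo-rotation, that is, $(\tilde f^k(x)-x)/k$ converges uniformly to a constant vector.

\begin{thm}\label{Thm:Three}
Assume that $n=3$ and that $\pi_1(M)$ is infinite. Then there is an undistorted $f\in G$ with a lift satisfying $\sup_{k,x} d(x,\tilde f^k(x))<\infty$. In particular, $f$ is non-spreading.
\end{thm}

Thus Theorem \ref{Thm:NPC} fails for $T^3$ and for every closed hyperbolic $3$-manifold.

\subsection{Width and the fragmentation metric}

For a small $\varepsilon>0$, let $\B\subset G$ be the set of elements which move every point by less than $\varepsilon$, and let $\|\cdot\|$ be the word norm associated to $\B$. Up to multiplicative constants, $\|\cdot\|$ does not depend on $\varepsilon$ and agrees with the fragmentation norm of any fixed finite cover by balls. It represents the quasi-isometry type of $G$, see \cite{MR18}. Note that it is not conjugation-invariant.

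The \emph{width} of a homotopy $H:X\times[0,1]\to M$ is the supremum of the lengths of its tracks $H(x,\cdot)$, see \cite{CS80}. For continuous $u,v:X\to M$, let $d_w(u,v)$ be the infimum of the widths of homotopies from $u$ to $v$.

\begin{dfn}
For an isotopy $\{f_t\}$, let $W(\{f_t\})$ be the $d_w$-distance between the maps $(x,t)\mapsto f_t(x)$ and $(x,t)\mapsto x$ on $M\times[0,1]$. For $f\in G$, let $W(f)$ be the infimum of $W(\{f_t\})$ over isotopies with $f_1=f$.
\end{dfn}

In other words, we ask for a continuous choice of short paths from $x$ to $f_t(x)$. These paths need not follow the isotopy, whose own tracks may be arbitrarily long. In non-positive curvature one can use geodesics, so that $W(\{f_t\})\leq \max_{x,t}d(x,\tilde f_t(x))$ for the lifted isotopy $\{\tilde f_t\}$.

\begin{thm}\label{Thm:Main}
Assume that $n\geq 5$. There is an integer $C$ such that every $f\in G$ can be written as
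\begin{equation}\label{eq:Powers}
f=g_1^{m_1}\cdots g_C^{m_C},\qquad g_i\in\B,\quad |m_i|\leq C(W(f)+1).
\end{equation}
Moreover, $C^{-1}W(f)\leq \|f\|\leq C^2(W(f)+1)$.
\end{thm}

\subsection{A criterion for arbitrary manifolds}

Without the curvature assumption, non-spreading does not imply distortion even in high dimensions, see Example \ref{Example:Suspension}. The general criterion uses the following quantity. For $f\in G$, let $w(f)$ be the infimum of the widths of those homotopies from $\id$ to $f$ which are homotopic, relative to their ends, to an isotopy.

\begin{thm}\label{Thm:Criterion}
Assume that $n\geq 5$. For $f\in G$, the following are equivalent:
\begin{itemize}
\item[1)] $f$ is distorted;
\item[2)] $\|f^k\|=o(k)$;
\item[3)] $w(f^k)=o(k)$.
\end{itemize}
\end{thm}

\begin{rem}
Previously, 1) was known to follow from the stronger assumption $\|f^k\|\log\|f^k\|=o(k)$, see \cite{Mil14} and \cite[Section 2]{MR18}. The logarithm disappears here because the number of factors $g_i$ in (\ref{eq:Powers}) does not depend on $f$.
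\end{rem}

The map in Theorem \ref{Thm:Three} has $W(f^k)$ bounded while $\|f^k\|$ grows linearly. Hence Theorems \ref{Thm:Main} and \ref{Thm:Criterion} also fail in dimension three. Our arguments do not cover non-smoothable manifolds, and they leave the following question open.

\begin{question}
Do Theorems \ref{Thm:NPC}, \ref{Thm:Main} and \ref{Thm:Criterion} hold for $n=4$?
\end{question}

\subsection{Squeezing}

Two observations drive \cite{SS24}. First, a map whose support can be squeezed is conjugate to a $C^0$-small one, and any number of such maps fit into a single homeomorphism as disjoint shrunk copies, see \cite[Section 3.1 and Lemma 6.1]{SS24}. Second, a quantity read off from a cyclic cover is bounded on $C^0$-small maps and therefore bounds word norms from below, see \cite[Sections 4 and 6]{SS24}. Our upper bounds also use squeezing and disjoint shrunk copies, and the proof of Theorem \ref{Thm:Three} also reads a quantity off a cyclic cover.

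The norms in \cite{SS24} are conjugation-invariant, so squeezing is free. For us it has a cost, and the task is to bound this cost by the width. We pack shrunk copies of the successive stages of an isotopy into a collar. This converts the isotopy into a \emph{slide}, a map which moves points along a family of disjoint arcs. A slide splits into boundedly many pieces which can be squeezed towards finitely many arcs, and these arcs are contracted by a power of a single small map.

Several ingredients are borrowed. Commutator identities for disjoint copies go back to \cite{Fis60} and were used for related purposes in \cite{CF06,BIP08,LRM18}. Decomposing an isotopy along handles and displacing a low-dimensional spine is the strategy of \cite{BIP08,Tsu08}. The usual isotopy extension theorem gives no control on the width, and we replace it by Proposition \ref{Prop:Cocore}, whose proof is modelled on Zeeman's sunny collapsing \cite{Zee63}. The map in Theorem \ref{Thm:Three} is a twist as in \cite[Example 6.8]{CF06}, performed along a Whitehead double. Counting sheets of a cyclic cover to compare disjoint surfaces is an idea from \cite{Kak92}.

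\section{Preliminaries}

\subsection{Fragmentation and smoothing}

We use the fragmentation lemma of Edwards and Kirby \cite{EK71}, in the form stated in \cite[Section 2]{MR18}. Given an open cover $O_1,\dots,O_k$ of $M$, every homeomorphism sufficiently close to the identity is a product $g_1\cdots g_k$ with $\supp g_i\subset O_i$.

Fix a finite cover of $M$ by interiors of smooth closed balls. We take $\varepsilon<1$ smaller than the injectivity radius, and so small that all elements of $\B$ fragment with respect to this cover. An isotopy is \emph{small} if it stays in $\B$. We also fix an open ball $B_0\subset M$ of diameter less than $\varepsilon$. The letter $C$ denotes constants which may change from line to line. Unless stated otherwise, they depend only on $M$ and on these choices.

\begin{lemma}\label{Lemma:Ball}
For every smooth closed ball $B\subset M$, the norm $\|\cdot\|$ is bounded on the homeomorphisms supported in $B$.
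\end{lemma}
\begin{proof}
Such a homeomorphism $g$ lies in $G$ by the Alexander trick. Choose $u\in G$ with $u(B)\subset B_0$. Then $ugu^{-1}\in\B$, so $\|g\|\leq 2\|u\|+1$.
\end{proof}

\begin{lemma}\label{Lemma:Smoothing}
If $n\geq 5$, every isotopy of $M$ is a uniform limit of smooth isotopies.
\end{lemma}
\begin{proof}
For $n\geq5$, every compactly supported homeomorphism of $\R^n$ is a uniform limit of compactly supported diffeomorphisms. This follows from the Alexander trick and \cite[Essay I, Theorem 4.1]{KS77}, see also \cite{Mul14}. If $\phi$ is such a diffeomorphism and $\phi_\lambda(x)=\lambda\phi(x/\lambda)$, then $\phi\phi_\lambda^{-1}$ is smoothly isotopic to the identity with compact support, and tends to $\phi$ as $\lambda\to0$. So the approximations may be taken smoothly isotopic to the identity.

Given $\eta>0$, cover $M$ by $n+1$ open sets, each a finite disjoint union of smooth open balls of diameter less than $\eta$. For a fine subdivision $\{t_i\}$ of $[0,1]$, each $f_{t_{i+1}}f_{t_i}^{-1}$ is a product of $n+1$ maps supported in these sets. Replace each of the finitely many factors by a smooth isotopy, supported in the same set, whose endpoint is very close to that factor. Performing these isotopies one after another gives a smooth isotopy within $(n+2)\eta$ of $\{f_t\}$.
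\end{proof}

\subsection{Properties of the width}

The function $d_w$ is symmetric and satisfies the triangle inequality. It does not increase when both maps are precomposed with the same continuous map. If two maps are within $C^0$-distance $\varepsilon$, then their $d_w$-distance is at most $\varepsilon$.

\begin{lemma}\label{Lemma:Width}
Let $\{f_t\}$ and $\{g_t\}$ be isotopies.
\begin{itemize}
\item[1)] $W(\{f_tg_t\})\leq W(\{f_t\})+W(\{g_t\})$ and $W(\{f_t^{-1}\})=W(\{f_t\})$.
\item[2)] Small isotopies have $W\leq\varepsilon$, and $W(\{uf_tu^{-1}\})\leq W(\{f_t\})+2\varepsilon\|u\|$ for $u\in G$.
\item[3)] Assume that $\{f_t\}$ has compact support in an open set $O$, with inclusion $\iota:O\to M$. If $q:O\to M$ is continuous and $q\circ f_t=q$ for all $t$, then $W(\{f_t\})\leq 2d_w(\iota,q)$.
\end{itemize}
\end{lemma}
\begin{proof}
Statements 1) and 2) follow from the properties of $d_w$ above, which also give $d_w(u,\id)\leq\varepsilon\|u\|$. For 3), let $H$ be a homotopy from $\iota$ to $q$. Let $\chi:O\to[0,1]$ be continuous, compactly supported and equal to $1$ on the support of the isotopy. Join $y\in O$ to $f_t(y)$ by following $H(y,\cdot)$ up to time $\chi(y)$, and then $H(f_t(y),\cdot)$ backwards from time $\chi(y)$. The two pieces meet because either $\chi(y)=1$ or $f_t(y)=y$. Outside $O$, use constant paths.
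\end{proof}

\begin{lemma}\label{Lemma:Comparison}
For every $f\in G$ we have $w(f)\leq 2W(f)\leq C\|f\|$ and
$$\limsup_{j\to\infty}\frac{W(f^j)}{j}\leq w(f).$$
\end{lemma}
\begin{proof}
Given a continuous family of paths from $x$ to $f_t(x)$, follow the path for $t=0$ backwards and then the path for $t=1$. This homotopy from $\id$ to $f_1$ is homotopic to $\{f_t\}$ relative to its ends, so $w\leq 2W$.

An element of $\B$ is a product of boundedly many maps supported in the balls of our fixed cover. Their Alexander isotopies have bounded width, by Lemma \ref{Lemma:Width} 3) with $q$ constant. Hence $W(f)\leq C\|f\|$.

Finally, let $L>w(f)$. By definition there are an isotopy $\{f_t\}$ ending at $f$ and a continuous family of paths $\Phi_{x,t}$ from $x$ to $f_t(x)$, constant for $t=0$ and of length at most $L$ for $t=1$. Replacing all paths by inscribed geodesic polygons with a common fine subdivision, we may also assume that all lengths are bounded by some $L'$. Consider the isotopy from $\id$ to $f^j$ given by $f_{t-i}f^i$ for $t\in[i,i+1]$, $0\leq i<j$. Join $x$ to $f_{t-i}f^i(x)$ by concatenating
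$$\Phi_{x,1},\ \Phi_{f(x),1},\ \dots,\ \Phi_{f^{i-1}(x),1},\ \Phi_{f^i(x),t-i}$$
and $j-i-1$ constant paths. This family is continuous in $(x,t)$, so $W(f^j)\leq jL+L'$.
\end{proof}

\subsection{Packing shrunk copies}

The next lemma is standard, see \cite{Fis60,CF06,LRM18}. The map $A$ in its proof is an infinite product of the same kind as the Rokhlin element of \cite{SS24}.

\begin{lemma}\label{Lemma:Packing}
For every sequence $g_1,g_2,\ldots\in\B$ there is a finite set $S\subset G$ such that $|g_j|_S\leq Cj$ for all $j$.
\end{lemma}
\begin{proof}
Choose a closed ball $Z$ in the interior of a larger closed ball $Z'$. After fragmenting and conjugating by finitely many fixed elements, it suffices to treat a sequence of maps $g_j$ supported in $Z$. Choose $R$ supported in $Z'$ such that the sets $R^i(Z)$, $i\geq0$, are pairwise disjoint and converge to a point. Choose $T$, supported in a still larger ball, such that the sets $T^j(Z')$, $j\geq0$, have the same property. The factors of
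$$A=\prod_{j\geq1,\ i\geq0}T^jR^ig_jR^{-i}T^{-j}$$
have disjoint supports whose diameters tend to zero, so $A\in G$. On $Z'$, the map $A_j=T^{-j}AT^j$ equals $\prod_{i\geq0}R^ig_jR^{-i}$. Hence $g_j=A_jRA_j^{-1}R^{-1}$, which is a word of length $4j+4$ in $A,R,T$.
\end{proof}

\section{Squeezing slides}

In Sections 3--5 we assume that $n\geq5$. We say that $f\in G$ has \emph{type} $(k,N)$ if $f=g_1^{m_1}\cdots g_k^{m_k}$ with $g_i\in\B$ and $|m_i|\leq N$.

\begin{dfn}
A \emph{flow box} is a smooth open embedding $e:X\times J\to M$, where $X$ is an $(n-1)$-manifold and $J$ is an open interval. It has \emph{width at most} $N$ if $d_w(e,q)\leq N$ for some continuous $q:X\times J\to M$ which does not depend on the $J$-coordinate. A \emph{slide} in $e$ is a homeomorphism with compact support in the image of $e$ which preserves every line $e(\{x\}\times J)$.
\end{dfn}

By Lemma \ref{Lemma:Width} 3), a compactly supported isotopy of slides in a flow box of width at most $N$ has $W\leq2N$.

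\begin{lemma}\label{Lemma:Arcs}
Let $\Gamma$ be a finite disjoint union of compact intervals, $\gamma:\Gamma\to M$ a smooth embedding and $N\geq1$. Assume that on each interval $\gamma$ is within $d_w$-distance $N$ of a constant map. Then there are $g\in\B$ and $1\leq m\leq CN$ such that $g^m(\gamma(\Gamma))\subset B_0$.
\end{lemma}
\begin{proof}
There is a homotopy of width at most $L=N+\diam M+1$ from $\gamma$ to a constant map with value in $B_0$. Replace its tracks by inscribed geodesic polygons with a common fine subdivision. Then the length $\lambda(x,s)$ of the track of $x$ up to time $s$ is continuous. Reparametrizing proportionally to $\lambda(x,s)+s$ makes all tracks $(L+1)$-Lipschitz.

Let $m=\lceil4(L+1)/\varepsilon\rceil$. Sampling this homotopy and smoothing, we get smooth maps $\gamma=\gamma_0,\gamma_1,\dots,\gamma_m$ with $\gamma_m(\Gamma)\subset B_0$, consecutive ones being $\varepsilon/3$-close. Joining them by suitably parametrized short geodesics gives a smooth map $H:\Gamma\times[0,m]\to M$ with
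$$H(\cdot,0)=\gamma,\qquad H(\Gamma\times\{m\})\subset B_0,\qquad |\partial_tH|<\varepsilon.$$
The domain has dimension two and $n\geq5$, so $H$ can be $C^\infty$-approximated by an embedding. After composing with a $C^1$-small diffeomorphism of $M$ to restore the first condition, we may assume that $H$ itself is an embedding. Extend $\partial_tH$ to a vector field on $M$ of norm less than $\varepsilon$, and let $g$ be its time-one map. Then $g\in\B$ and $g^m\circ\gamma=H(\cdot,m)$.
\end{proof}

\begin{prop}\label{Prop:Slides}
Let $N\geq1$. Every slide in a flow box of width at most $N$ has type $(5n,CN)$.
\end{prop}
\begin{proof}
In the coordinates of the flow box, write the slide as $\sigma(x,s)=(x,\phi_x(s))$, where each $\phi_x$ is increasing. Let $\supp\sigma\subset K\times J'$, with $K$ compact and $J'$ a compact interval. Let $J''\subset J$ be a compact interval containing $J'$ in its interior.

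Using a fine triangulation of $X$, cover $K$ by open sets $O_1,\dots,O_n$, each a finite disjoint union of open discs. We take these discs $\Delta$ so small that $\diam e(\Delta\times\{s\})<\varepsilon$ for all $s\in J''$. A partition of unity gives functions $0=\lambda_0\leq\dots\leq\lambda_n\leq1$ on $X$, such that $\lambda_n=1$ on $K$ and $\lambda_i-\lambda_{i-1}$ has compact support in $O_i$. Define slides
$$\sigma_i(x,s)=\big(x,\ (1-\lambda_i(x))s+\lambda_i(x)\phi_x(s)\big),\qquad \tau_i=\sigma_i\sigma_{i-1}^{-1}.$$
Then $\sigma=\tau_n\cdots\tau_1$, and $\tau_i$ has compact support in $O_i\times J'$.

Fix $i$ and apply Lemma \ref{Lemma:Arcs} to the arcs $e(\{x\}\times J')$, where $x$ runs over the centres of the discs of $O_i$. We get $g\in\B$ and $m\leq CN$ such that $g^{-m}(B_0)$ is a neighbourhood of these arcs. There is a homeomorphism $r$, supported in $O_i\times J''$ and acting radially on each disc $\Delta\times\{s\}$, which squeezes $\supp\tau_i$ into this neighbourhood. By the choice of the discs, $r\in\B$. The map $h=g^mr\tau_ir^{-1}g^{-m}$ is supported in $B_0$, so $h\in\B$ as well. Thus $\tau_i=r^{-1}g^{-m}hg^mr$ has type $(5,CN)$.
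\end{proof}

\section{Proof of Theorem \ref{Thm:Main}}

\subsection{Isotopies supported in a collar}

\begin{prop}\label{Prop:Collar}
Let $X$ be a closed $(n-1)$-manifold and $X\times(-1,2)\subset M$ a smooth collar whose lines $\{x\}\times(-1,2)$ have diameter less than $\varepsilon$. Let $\{f_t\}$ be a smooth isotopy with compact support in $X\times(\frac12,1)$, and let $W(\{f_t\})\leq N$, $N\geq1$. Then $f_1$ has type $(5n+2,CN)$.
\end{prop}
\begin{proof}
Let $T$ be a smooth slide in the collar with $T(x,s)=(x,s/2)$ for $s\in[0,1]$. Then $T\in\B$. For a large integer $m$, put $\phi_i=f_{1-i/m}$ and form the product of disjoint shrunk copies
$$a=\prod_{i=0}^mT^i\phi_iT^{-i}.$$
The $i$-th factor is supported in $X\times(2^{-i-1},2^{-i})$. Since $\phi_0=f_1$ and $\phi_m=\id$,
$$aTa^{-1}T^{-1}=f_1\theta,\qquad\text{where}\quad\theta=\prod_{i=1}^mT^i\phi_i\phi_{i-1}^{-1}T^{-i}.$$
The maps $\phi_i\phi_{i-1}^{-1}$ tend to the identity uniformly as $m\to\infty$, and $T$ does not increase distances in a product metric on $X\times[0,1]$. Hence $\theta\in\B$ for large $m$.

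We have $f_1=(aTa^{-1})T^{-1}\theta^{-1}$, and $aTa^{-1}$ is a slide in the flow box $e=a|_{X\times(-1,2)}$. By Proposition \ref{Prop:Slides}, it remains to bound the width of $e$.

Let the isotopy be supported in $X\times[\alpha,\beta]$, where $\frac12<\alpha<\beta<1$. For $s\in[2^{-i}\alpha,2^{-i}\beta]$, $0\leq i\leq m$, put $(\tau(s),\nu(s))=(1-i/m,2^is)$. Extend $(\tau,\nu)$ continuously to $(-1,2)$, so that its remaining values lie in the path-connected set
$$\big(\{0\}\times[\alpha,\beta]\big)\cup\big([0,1]\times\{\alpha,\beta\}\big).$$
For $(\tau,\nu)$ in this set we have $f_\tau(x,\nu)=(x,\nu)$. It follows that, for all $(x,s)$, the points $a(x,s)$ and $f_{\tau(s)}(x,\nu(s))$ lie on the same line of the collar. Consider the four maps sending $(x,s)$ to
$$a(x,s),\qquad f_{\tau(s)}(x,\nu(s)),\qquad(x,\nu(s)),\qquad(x,\alpha).$$
Their consecutive $d_w$-distances are at most $\varepsilon$, $N$ and $\varepsilon$. So $e$ has width at most $N+2$.
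\end{proof}

\subsection{Straightening a cocore}

The following proposition is an isotopy extension theorem with control on the width.

\begin{prop}\label{Prop:Cocore}
Let $U\subset M$ be open and $p\leq n-3$. Let $\R^p\times D^{n-p}$ be smoothly embedded in $U$ as a closed subset, and put $Q=\R^p\times\{0\}$. Let $\{f_t\}$ be a smooth isotopy with compact support in $U$, and let $W(\{f_t\})\leq N$, $N\geq1$. Then there is a factorization into smooth isotopies
$$f_t=\kappa_t^{-1}\,\sigma^{4p}_t\cdots\sigma^0_t\,\theta_t\,b_t\,\rho_t^{-1}$$
such that
\begin{itemize}
\item[1)] $\{\kappa_t\}$, $\{\theta_t\}$ and $\{\rho_t\}$ are small;
\item[2)] each $\{\sigma^i_t\}$ is a compactly supported isotopy of slides in a flow box of width at most $N+2$;
\item[3)] $\{b_t\}$ has compact support in $U\setminus Q$, and $W(\{b_t\})\leq CN$.
\end{itemize}
\end{prop}
\begin{proof}
Rescaling $\R^p$, we may assume that $f_t=\id$ on $\{|x|\geq1\}\times D^{n-p}$. The proof has five steps.

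\textbf{Making the trace immersed:} Let $\Lambda$ bound the norm of the $D^{n-p}$-component of the vector fields $(df_t)^{-1}\partial_tf_t$ on $\R^p\times D^{n-p}$. Choose a small open ball $D'\subset D^{n-p}$ around $0$, such that $f_t(\{x\}\times D')$ has diameter less than $\varepsilon/4$ for all $|x|\leq4$ and all $t$. Choose an embedded smooth curve $c:[0,1]\to D'$ with $c(0)=0$ and $|c'|>\Lambda$, and put
\begin{equation}\label{eq:Trace}
F(x,t)=f_t(x,c(t)).
\end{equation}
By the choice of $\Lambda$, the map $F:\R^p\times[0,1]\to U$ is an immersion. Each $F(\cdot,t)$ is a proper embedding. Write
$$x\prec x'\quad\text{if}\quad F(x,t)=F(x',t')\ \text{ for some }t<t'.$$
No point with $|x|\geq1$ takes part in this relation, because $c$ is injective and every $f_t$ fixes $\{x\}\times D^{n-p}$ pointwise.

\textbf{Bounding chains:} Consider $C^\infty$-small perturbations of $F$ supported in $\{|x|\leq\frac52\}\times[0,1]$. By compactness and the local injectivity of immersions, their double points involve only points with $|x|<2$. We claim that for a generic such perturbation
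\begin{equation}\label{eq:No_Chains}
\text{there is no chain }x_0\prec x_1\prec\dots\prec x_{p+1}.
\end{equation}
Such a chain either consists of distinct points, or contains a cycle $y_0\prec\dots\prec y_j=y_0$ with $1\leq j\leq p+1$ and $y_1,\dots,y_j$ distinct. In the first case put $j=p+1$ and $y_l=x_l$. In both cases we have $j$ equations
$$F(y_{l-1},t_l)=F(y_l,t_l'),\qquad t_l<t_l'.$$
Fix the set of indices $l$ for which $t'_l=t_{l+1}$, read cyclically in the second case. Form the graph whose vertices are the distinct points of $\R^p\times[0,1]$ occurring in the equations, and whose edges are the equations. It has no cycle, since a cycle would give $t_1<t_1'=t_2<\dots<t_j'=t_1$. Thus the equations impose a condition of codimension $jn\geq j(p+3)$. The number of unknowns is at most $(j+1)p+2j$ in the first case and $jp+2j$ in the second. Both numbers are smaller than $j(p+3)$. So (\ref{eq:No_Chains}) follows from the multijet transversality theorem \cite[Chapter II]{GG73}, applied after extending $F$ to a slightly larger time interval.

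The perturbed map has the form $\kappa_t(F(x,t))$, for a smooth family of $C^1$-small diffeomorphisms $\kappa_t$ with compact support in $U\setminus(\{|x|\geq3\}\times D^{n-p})$. Replacing $\kappa_t$ by $\kappa_0^{-1}\kappa_t$ does not affect double points, so we may assume that $\{\kappa_t\}$ is a small isotopy. From now on we write $f_t$ for $\kappa_tf_t$ and define $F$ by (\ref{eq:Trace}). Then (\ref{eq:No_Chains}) holds, $f_t=\id$ on $\{|x|\geq3\}\times D^{n-p}$, and
\begin{equation}\label{eq:Close}
W(\{f_t\})\leq N+1,\qquad d\big(F(x,t),f_t(x,0)\big)<\varepsilon/2\quad\text{for }|x|\leq4.
\end{equation}

\textbf{A height function:} We construct a smooth $h:\R^p\to[0,p]$ such that
\begin{equation}\label{eq:Height}
x\prec x'\ \Longrightarrow\ h(x')\geq h(x)+1.
\end{equation}
Since $F$ is locally injective, the pairs of distinct points with the same image form a compact set, and $t\neq t'$ on this set. Hence $\prec$ is a compact subset of $\R^p\times\R^p$. For $j\geq1$, let $E_j$ be the set of last points of chains $x_0\prec\dots\prec x_j$. It is compact, and $E_{p+1}=\emptyset$.

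Put $h_{p+1}=0$ and proceed downwards. Suppose that $h_{j+1}$ equals $1$ near $E_{j+1}$. The set of points $x$ such that $h_{j+1}=1$ near every $x'\succ x$ is open, and it contains $E_j$. Choose a smooth $h_j:\R^p\to[0,1]$, supported in this set and equal to $1$ near $E_j$. Now let $h=h_1+\dots+h_p$. If $x\prec x'$, then $h_1(x')=1$ and $h_{j+1}(x')\geq h_j(x)$ for $1\leq j\leq p$. Summing gives (\ref{eq:Height}).

\textbf{Construction of the slides:} We move the points of $Q$ along their tracks in order of increasing height. Let $\psi:\R\to[0,1]$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\beta:\R^p\to[0,1]$ be smooth, equal to $1$ on $\{|x|\leq3\}$ and supported in $\{|x|<4\}$. For $s\in[0,4p+1]$ and $t\in[0,1]$, set
$$\mu_s(x)=\beta(x)\psi(s-4h(x)),\qquad\iota_{s,t}(x)=F(x,t\mu_s(x)).$$
Then $\iota_{0,t}(x)=(x,0)$ and $\iota_{4p+1,t}(x)=F(x,t\beta(x))$.

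Each $\iota_{s,t}$ is a proper embedding. Indeed, it is the restriction of the immersion $F$ to a graph, and it equals $\iota_{0,t}$ outside a compact set. If it identified two distinct points, we could label them $x,x'$ so that $t\mu_s(x)<t\mu_s(x')$, and then $x\prec x'$. This gives $\beta(x)=\beta(x')=1$ and $h(x')>h(x)$. Hence $\mu_s(x')\leq\mu_s(x)$, a contradiction.

Fix $i\in\{0,\dots,4p\}$. For $s\in[i,i+1]$, the function $\partial_s\mu_s$ vanishes outside the compact set
$$Y_i=\supp\beta\cap\{i-1\leq4h\leq i+1\}.$$
If $Y_i$ is empty, put $\sigma^i_t=\id$. Otherwise, (\ref{eq:Height}) shows that $F$ is injective on $Y_i\times[0,1]$. Hence a smooth extension of $F$ embeds a neighbourhood $Y\times J$ of this set, where $J$ is an open interval. The normal bundle of this embedding is pulled back from a bundle $\pi:X\to Y$. A thin tubular neighbourhood therefore gives a flow box $e:X\times J\to U$ which restricts to $F$ on $Y\times J$. By (\ref{eq:Close}), we can arrange that $e(\xi,\tau)$ is $\varepsilon$-close to $f_{\bar\tau}(\pi(\xi),0)$, where $\bar\tau$ is the point of $[0,1]$ nearest to $\tau$. Comparing with the map $(\xi,\tau)\mapsto(\pi(\xi),0)$, we see that $e$ has width at most $N+2$.

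The map $(x,s,t)\mapsto(\iota_{s,t}(x),s,t)$ is a proper embedding. So there is a smooth family of functions $\chi_{s,t}$, for $s\in[i,i+1]$ and $t\in[0,1]$, supported in a compact subset of the flow box, with
$$\chi_{s,t}(\iota_{s,t}(x))=\partial_s\mu_s(x)\quad\text{for all }x\in\R^p.$$
Along $\iota_{s,t}$, the vector field $t\chi_{s,t}\,e_*\partial_\tau$ equals $\partial_s\iota_{s,t}$. Let $\sigma^i_t$ be its flow from $s=i$ to $s=i+1$. Then $\{\sigma^i_t\}$ is a smooth isotopy of slides in $e$, and $\sigma^i_t\circ\iota_{i,t}=\iota_{i+1,t}$. The product $\sigma_t=\sigma_t^{4p}\cdots\sigma^0_t$ thus satisfies $\sigma_t(x,0)=F(x,t\beta(x))$.

\textbf{Conclusion:} Let $\{\zeta_t\}$ be a smooth isotopy of $D^{n-p}$, compactly supported in $D'$, with $\zeta_t(0)=c(t)$. The formula $\rho_t(x,y)=(x,\zeta_{t\beta(x)}(y))$ defines a small isotopy. Since $f_t=\id$ wherever $\beta\neq1$, we have $f_t\rho_t(x,0)=F(x,t\beta(x))$. So $b'_t=\sigma_t^{-1}f_t\rho_t$ has compact support in $U$ and fixes $Q$ pointwise.

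The vector field generating $\{b_t'\}$ vanishes on $Q$. Multiply it by a cut-off function which equals $1$ near $Q$ and is supported where the field has norm less than $\varepsilon$. The result generates a small isotopy $\{\theta_t\}$ which agrees with $\{b'_t\}$ near $Q$. Then $b_t=\theta_t^{-1}b_t'$ has compact support in $U\setminus Q$, and we have the required factorization. The bound on $W(\{b_t\})$ follows from this factorization and Lemma \ref{Lemma:Width}.
\end{proof}

\subsection{Induction on handles}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
The lower bound for $\|f\|$ is part of Lemma \ref{Lemma:Comparison}, and the upper bound follows from (\ref{eq:Powers}). By Lemma \ref{Lemma:Smoothing}, after multiplying $f$ by an element of $\B$, it remains to prove the following. If $\{f_t\}$ is a smooth isotopy with $W(\{f_t\})\leq N$, $N\geq1$, then $f_1$ has type $(C,CN)$.

Fix a handle decomposition of $M$, ordered by index. Let $U_j$ be the interior of the union of the first $j$ handles. We prove the statement for isotopies with compact support in $U_j$ by induction on $j$, allowing the constants to depend on $j$.

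We start with the union $M_*$ of the handles of index at most two. It can be isotoped into any neighbourhood of its spine $\Theta$, which is a compact union of finitely many submanifolds of dimension at most two. Since $n\geq5$, a small isotopy moves $\Theta$ off itself. Moreover, $\operatorname{int}M_*\setminus\Theta\cong\partial M_*\times\R$. Hence a fixed diffeomorphism $u\in G$ maps $M_*$ into the part $\partial M_*\times(\frac12,1)$ of a collar as in Proposition \ref{Prop:Collar}. If $\{f_t\}$ is supported in $M_*$, the statement follows from Lemma \ref{Lemma:Width} 2) and that proposition, applied to $\{uf_tu^{-1}\}$.

Now suppose that the $j$-th handle $D^p\times D^{n-p}$ has index $n-p\geq3$, and that $\{f_t\}$ has compact support in $U_j$. The set $\operatorname{int}D^p\times D^{n-p}$ is closed in $U_j$, so Proposition \ref{Prop:Cocore} applies, with $Q$ the open cocore. By Proposition \ref{Prop:Slides}, all factors of $f_1$ other than $b_1$ have type $(C,CN)$.

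Pushing radially away from the cocore gives a diffeomorphism $u$ which maps the support of $\{b_t\}$ into $U_{j-1}$. Although $u$ depends on $\{b_t\}$, it is supported in a fixed closed ball around the handle. Hence $\|u\|\leq C$ by Lemma \ref{Lemma:Ball}, and $W(\{ub_tu^{-1}\})\leq CN$ by Lemma \ref{Lemma:Width} 2). By induction, $ub_1u^{-1}$ has type $(C,CN)$. The same then holds for $b_1$ and for $f_1$.
\end{proof}

\section{Proof of Theorems \ref{Thm:Criterion} and \ref{Thm:NPC}}

\begin{proof}[Proof of Theorem \ref{Thm:Criterion}]
On the subgroup generated by a finite set $S$, the norm $\|\cdot\|$ is bounded by a multiple of $|\cdot|_S$. So 1) implies 2). By Lemma \ref{Lemma:Comparison}, 2) implies 3).

Assume 3) and let $j\geq1$. Choose $k$ with $w(f^k)<k/j^2$. By Lemma \ref{Lemma:Comparison}, some multiple $k_j$ of $k$ satisfies $W(f^{k_j})+1\leq k_j/j^2$. Theorem \ref{Thm:Main} gives
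$$f^{k_j}=g_{j,1}^{m_{j,1}}\cdots g_{j,C}^{m_{j,C}},\qquad g_{j,i}\in\B,\quad|m_{j,i}|\leq Ck_j/j^2.$$
List the elements $g_{j,i}$ lexicographically and apply Lemma \ref{Lemma:Packing}. We obtain a finite set $S$, which we may take to contain $f$, with $|g_{j,i}|_S\leq Cj$. Hence $|f^{k_j}|_S\leq Ck_j/j$. The sequence $|f^k|_S$ is subadditive, so $|f^k|_S/k$ converges to its infimum, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:NPC}]
Every element of $\B$ has a lift which moves points by less than $\varepsilon$. Therefore $\diam\tilde f^k(\mathcal D)\leq\diam\mathcal D+2\varepsilon\|f^k\|$, and distorted elements are non-spreading, as in \cite{Mil14}.

Conversely, let $f$ be non-spreading. Let $\tilde f$ be the endpoint of a lifted isotopy, so that it commutes with the deck group $\pi$. Let $Z$ be the centre of $\pi$. Every $z\in Z$ has bounded displacement function, so it is a translation of the Euclidean factor of $\widetilde M$, see \cite[Chapter II.6]{BH99}. The translations $z^t$, $t\in[0,1]$, commute with $\pi$ and descend to a loop of isometries of $M$. Thus $z^{-1}\tilde f^k$ is also the endpoint of a lifted isotopy. The geodesic homotopy from $\id$ to $z^{-1}\tilde f^k$ is equivariant, and it is equivariantly homotopic to that isotopy relative to its ends. So
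\begin{equation}\label{eq:Geodesic}
w(f^k)\leq\max_x d\big(x,z^{-1}\tilde f^k(x)\big)\quad\text{for every }z\in Z.
\end{equation}

Fix a finite generating set $\mathcal S$ of $\pi$ and a point $x_0\in\widetilde M$. Fix a compact $\mathcal D$ which contains $x_0$ and $\mathcal Sx_0$ and whose translates cover $\widetilde M$. The function $\varphi(y)=\max_{s\in\mathcal S}d(y,sy)$ is convex and $Z$-invariant.

We claim that the set $\{\varphi\leq\varphi(x_0)+1\}$ lies within some distance $A$ of $Zx_0$. Indeed, write a point of this set as $\gamma y'$ with $\gamma\in\pi$ and $y'\in\mathcal D$. The elements $\gamma^{-1}s\gamma$, $s\in\mathcal S$, move $y'$ by a bounded amount, so they lie in a fixed finite set. Since they determine $\gamma$ modulo $Z$, the element $\gamma$ lies in one of finitely many cosets of $Z$. The claim follows.

Convexity of $\varphi$ along a shortest geodesic from $Zx_0$ to $y$ now gives
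$$d(y,Zx_0)\leq(A+1)(\varphi(y)+1)\quad\text{for all }y\in\widetilde M.$$
Since $\tilde f$ commutes with $\pi$, we have $\varphi(\tilde f^k(x_0))\leq\diam\tilde f^k(\mathcal D)=o(k)$. Hence there are $z_k\in Z$ with $d(\tilde f^k(x_0),z_kx_0)=o(k)$. The map $z_k^{-1}\tilde f^k$ then moves the points of $\mathcal D$, and by equivariance all points, by $o(k)$ uniformly. By (\ref{eq:Geodesic}) and Theorem \ref{Thm:Criterion}, $f$ is distorted.
\end{proof}

\section{Proof of Theorem \ref{Thm:Three}}

In this section $n=3$ and $\pi_1(M)$ is infinite.

\subsection{Construction of $f$}

By geometrization and Agol's theorem, $M$ has a finite orientable cover $M'$ with $b_1(M')>0$, see \cite{Agol13,AFW15}. Compressing a surface which represents a non-zero homology class, we find a closed connected two-sided non-separating $\pi_1$-injective surface $\Sigma\subset M'$, possibly a sphere. Choose $\gamma\in\pi_1(M')\subset\pi_1(M)$ with non-zero intersection number with $\Sigma$. In particular, $\gamma$ has infinite order.

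Take a small unknot in $M$, push a finger out of it along a loop representing $\gamma$, and clasp the finger with the unknot. The resulting knot $K$ bounds an immersed disc with a single clasp. It has a lift $\widetilde K\subset\widetilde M$ which bounds a disc crossed once by $\gamma\widetilde K$, once by $\gamma^{-1}\widetilde K$ and by no other lift. Linking numbers are defined in the simply connected manifold $\widetilde M$, and
\begin{equation}\label{eq:Linking}
\lk(\widetilde K,\gamma\widetilde K)=\pm1.
\end{equation}
Let $V\cong\R/\Z\times D^2$ be a closed tubular neighbourhood of $K$. Let $\widetilde V$ be its lift around $\widetilde K$, and let $V'$ be the image of $\widetilde V$ in $M'$. Both project homeomorphically to $V$.

Choose a smooth $\chi:D^2\to[0,1]$ which equals $1$ near $0$ and vanishes near $\partial D^2$. Define
$$f(s,z)=(s+\chi(z),z)\ \text{ on }V,\qquad f=\id\ \text{ outside }V.$$
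Clearly $f\in G$. Its lift supported in the preimage of $V$ preserves every translate of $\widetilde V$, so all powers of this lift move points by at most $\diam\widetilde V$. Since $V\to M$ is null-homotopic, Lemma \ref{Lemma:Width} 3) shows that $W(f^k)$ is bounded as well.

\begin{lemma}\label{Lemma:Winding}
For every $g\in\Homeo_0(M')$, each loop in $V'\setminus g(\Sigma)$ is null-homotopic in $V'$.
\end{lemma}
\begin{proof}
Let $c$ be such a loop, with winding number $m$ in $V'$. It is null-homotopic in $M'$. Since $g(\Sigma)$ is two-sided and $\pi_1$-injective, its complement is $\pi_1$-injective too. So $c$ bounds a singular disc in $M'\setminus g(\Sigma)$. Lift the disc so that its boundary $\tilde c$ lies in $\widetilde V$. The lift lies in one component of the preimage of $M'\setminus g(\Sigma)$. The element $\gamma$ does not preserve this component, because it has non-zero intersection number with $g(\Sigma)$. Hence $\gamma\tilde c$ misses the lifted disc, and (\ref{eq:Linking}) gives $0=\lk(\tilde c,\gamma\tilde c)=\pm m^2$.
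\end{proof}

\subsection{Spread in the cyclic cover}

For $P\subset M'$, denote by $\widehat P$ the preimage of $P\cap V'$ in the universal cover $\R\times D^2$ of $V'$. The \emph{extent} of a subset of $\R\times D^2$ is the diameter of its projection to $\R$. Fix a collar $P_0=\Sigma\times[-1,1]$, and call its images under $\Homeo_0(M')$ \emph{walls}. For a wall $P$, let $\varrho(P)$ be the supremum of the extents of connected subsets of $(\R\times D^2)\setminus\widehat P$.

\begin{lemma}\label{Lemma:Walls}
Let $P$ be a wall.
\begin{itemize}
\item[1)] $\varrho(P)$ is finite, and $\widehat P$ contains a compact connected set which separates the two ends of $\R\times D^2$.
\item[2)] If $P'$ is a wall disjoint from $P$, then $|\varrho(P)-\varrho(P')|\leq1$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $P=g(P_0)$. By Lemma \ref{Lemma:Winding}, the covering $\R\times D^2\to V'$ has a continuous section over $V'\setminus g(\Sigma)$. This section is bounded on the compact set $V'\setminus\operatorname{int}P$. Every connected set disjoint from $\widehat P$ lies in one translate of the image of that compact set, so $\varrho(P)<\infty$.

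If $2L>\varrho(P)$, the compact set $\widehat P\cap([-L,L]\times D^2)$ separates $(-\infty,-L)\times D^2$ from $(L,\infty)\times D^2$. By the Phragm\'en--Brouwer property of the ball $[-L-1,L+1]\times D^2$, see \cite[Chapter II]{Wil49}, so does one of its components $A$. This proves 1).

Let $[a,b]$ be the projection of $A$ to $\R$. A connected set of extent greater than $b-a+1$ contains, for some integer $j$, points below height $a+j$ and points above height $b+j$. It therefore meets the translate of $A$ by $j$, which lies in $\widehat P$. So $\varrho(P)\leq b-a+1$. On the other hand, $A$ is disjoint from $\widehat{P'}$, so $b-a\leq\varrho(P')$. Statement 2) follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Three}]
It remains to show that $\|f^k\|$ grows linearly. Fix a wall $P_1$ disjoint from $P_0$. Decreasing $\varepsilon$, we may assume that it is smaller than the distance between $P_0$ and $P_1$ in $M'$.

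Let $f^k=g_1\cdots g_m$ with $g_i\in\B$. Lift each $g_i$ to $g_i'\in\Homeo_0(M')$ moving points by less than $\varepsilon$. For small $\varepsilon$ this is possible because $G$ is locally contractible \cite{EK71}. Both $P_0$ and $g_i'(P_0)$ are disjoint from $P_1$. Applying $g'_1\cdots g'_{i-1}$ to these three walls and using Lemma \ref{Lemma:Walls} 2) twice for each $i$, we get
$$\varrho\big(g_1'\cdots g_m'(P_0)\big)\leq\varrho(P_0)+2m.$$

Let $f'\in\Homeo_0(M')$ be the lift of $f$ supported in the preimage of $V$. Then $g'_1\cdots g'_m=(f')^k\delta$, where $\delta\in\Homeo_0(M')$ is one of the finitely many deck transformations of $M'\to M$. Let $A$ be a set given by Lemma \ref{Lemma:Walls} 1) for the wall $\delta(P_1)$. Its extent is at most a constant $C$ independent of $k$. It meets both $\R\times\{0\}$ and $\R\times\partial D^2$. Hence its image under $(s,z)\mapsto(s+k\chi(z),z)$ has extent at least $k-C$. This image is connected and disjoint from the preimage of the wall $(f')^k\delta(P_0)$. Therefore
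$$k-C\leq\varrho\big((f')^k\delta(P_0)\big)\leq\varrho(P_0)+2m.$$
Thus $\|f^k\|\geq k/2-C$, and $f$ is undistorted.
\end{proof}

\section{An auxiliary example}

We close with an example showing that condition 3) of Theorem \ref{Thm:Criterion} cannot in general be replaced by non-spreading.

\begin{ex}\label{Example:Suspension}
View $S^3$ as the group of unit quaternions. Let $M$ be the mapping torus of the diffeomorphism $(x,y)\mapsto(x,xy)$ of $S^3\times S^3$, and let $f$ be the time-one map of the suspension flow. On $\widetilde M=S^3\times S^3\times\R$, the flow translates the last coordinate, so $f$ is non-spreading.

Every non-trivial deck transformation acts non-trivially on $H_3(\widetilde M)$, so it is not isotopic to the identity. Consequently, all isotopies from $\id$ to $f^k$ have lifts with the same endpoint, namely the translation by $k$. Hence $w(f^k)$ grows linearly, and $f$ is undistorted by Theorem \ref{Thm:Criterion}.
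\end{ex}

\end{document}
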